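\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\Lcl}{L^{\rm cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hs}[1]{\lVert#1\rVert_{\rm HS}}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Lieb--Thirring inequalities below $3/2$]{Sharp Lieb--Thirring inequalities below the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
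We study the optimal constant in the Lieb--Thirring inequality for eigenvalue moments of order $\gamma$. In every dimension $d\ge2$, we prove that it equals the semiclassical constant for all $\gamma\ge\gamma_d$, where $\gamma_d<3/2$, and that no optimizing potential exists. The threshold $3/2$ of Laptev and Weidl is therefore optimal only in dimension one.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Lieb--Thirring inequalities, which are the many-body counterparts of the Gagliardo--Nirenberg--Sobolev inequalities. For $\gamma\ge1$, let
\begin{equation}\label{eq:var-prob}
L(\gamma,d)=\sup\frac{\Tr(-\Delta-V)_-^\gamma}{\int_{\R^d}V^{\gamma+d/2}},
\end{equation}
where $V\ge0$ ranges over the nonzero functions in $L^{\gamma+d/2}(\R^d)$. By Weyl's law, $L(\gamma,d)$ is at least
\[
\Lcl(\gamma,d)=(2\pi)^{-d}\int_{\R^d}(1-\abs\xi^2)_+^\gamma\di\xi .
\]
Lieb and Thirring \cite{LT} conjectured that the two constants agree for $\gamma\ge3/2$, on a strictly larger range of exponents if $d\ge2$, and down to $\gamma=1$ if $d\ge3$. The Poincar\'e--Sobolev inequalities of Benguria, Vallejos and Van Den Bosch \cite{BVV1,BVV2} arose from this question. They estimate the gradient error in an inequality of Nam \cite{Nam} whose leading constant is almost semiclassical. Here we reach exponents below $3/2$ with the exact semiclassical constant, and with a gradient term of the favourable sign.

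We obtain the following.
\begin{itemize}
\item The {\bf sharp constant} in \eqref{eq:var-prob} on an interval of exponents below $3/2$, for every $d\ge2$.
\item {\bf Non-existence} of optimizers for these exponents and all larger ones.
\item A {\bf strict improvement} of the best known bound on $L(1,d)$ for $d\ge3$.
\end{itemize}

\begin{theorem}\label{thm:main}
For every $d\ge2$ there is $\gamma_d<3/2$ such that
\[
L(\gamma,d)=\Lcl(\gamma,d)\qquad\text{for all }\gamma\ge\gamma_d .
\]
For these $\gamma$, the supremum in \eqref{eq:var-prob} is not attained.
\end{theorem}

For $\gamma\ge3/2$, the equality $L=\Lcl$ was proved in \cite{LT,AL} when $d=1$, and by Laptev and Weidl \cite{LW} in all dimensions (see also \cite{BL}). It fails for $\gamma<1$ \cite{HR}, for $\gamma<3/2$ when $d=1$, and for $\gamma$ close to $1$ when $d=2$ \cite{LT}. The one-dimensional constants were recently found in \cite{RS} for $\gamma=1$ and in \cite{OA} for $1/2<\gamma<3/2$. Lifting them to higher dimensions gives bounds which exceed $\Lcl$ for every $\gamma<3/2$. We know of no published case of the equality $L=\Lcl$ with $\gamma<3/2$. Optimizers with finitely many eigenvalues were excluded for $\gamma>\max(0,2-d/2)$ in \cite{FGL}. We refer to \cite{Fr} for a survey.

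We do not compute $\gamma_d$, and the proof gives a value very close to $3/2$. In particular, it does not settle the conjecture for $\gamma=1$.

Theorem~\ref{thm:main} follows from a stronger inequality for density matrices. We write $\rho_\Gamma(x)=\Gamma(x,x)$, and denote the Thomas--Fermi energy density by
\[
e^{\rm TF}_\gamma(\rho)=\sup_{v\ge0}\Big(\rho v-\gamma^{-1}\Lcl(\gamma,d)\,v^{\gamma+d/2}\Big).
\]

\begin{theorem}\label{thm:gradient}
For every $d\ge2$ there are $\gamma_d\in(1,3/2)$ and $c_d>0$ with the following property. If $\gamma_d\le\gamma\le3/2$ and $q=\gamma/(\gamma-1)$, then every trace class operator $\Gamma\ge0$ on $L^2(\R^d)$ satisfies
\begin{equation}\label{eq:gradient}
\Tr(-\Delta\Gamma)+\frac1q\Tr\Gamma^q\ge\int_{\R^d}e^{\rm TF}_\gamma(\rho_\Gamma)+c_d\int_{\R^d}\abs{\nabla\sqrt{\rho_\Gamma}}^2 .
\end{equation}
\end{theorem}

Slowly varying potentials saturate the inequality at $\gamma=3/2$, so continuity of $L(\gamma,d)$ in $\gamma$ is of no help. We show instead that the deficit at $\gamma=3/2$ controls a gradient term, and that a small change of $\gamma$ costs a small multiple of the same term.

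The gradient term is obtained in Section~\ref{sec:gain}. Section~\ref{sec:periodic} contains a local Weyl law whose error involves only $\int\abs{\nabla V}^2$. It rests on a weighted form of the trace identities of Harrell and Stubbe \cite{HS,St}. In Section~\ref{sec:lowering} we lower the exponent for potentials bounded above and below, and in Section~\ref{sec:localization} we remove this restriction and prove both theorems. There we cut along level sets of the density, as in \cite{LLS,SS}, and average over the position of the cuts, as in \cite[Lemma 2.1]{BVV2}. Section~\ref{sec:sum} treats $\gamma=1$.

\section{The exponent $3/2$}\label{sec:gain}

In this section we prove \eqref{eq:gradient} for $\gamma=3/2$. We first fix some notation.

A \emph{state} is a bounded operator $\Gamma=\sum_n|u_n\rangle\langle u_n|$ on $L^2(\R^d)$, where the $u_n$ need not be orthonormal. Its densities are $\rho_\Gamma=\sum\abs{u_n}^2$ and $\tau_\Gamma=\sum\abs{\nabla u_n}^2$. The state is \emph{finite} if both densities are integrable. It is \emph{periodic} if it commutes with the translations of a lattice $L\Z^d$ and both densities are locally integrable. In the periodic setting, integrals, measures of sets and traces are taken per cell, and no constant depends on $L$. The functional
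\[
W(\rho)=\int\abs{\nabla\sqrt\rho}^2
\]
is subadditive, and $W(\rho_\Gamma)\le\int\tau_\Gamma$ by \cite{HO}.

Let $f\in C^1(\R)$ be convex and vanish on $[0,\infty)$. For $t,v\ge0$, put
\[
f^*(t)=\sup_{E\in\R}\big(-Et-f(E)\big),\qquad \ell_f(v)=(2\pi)^{-d}\int_{\R^d} f(\abs\xi^2-v)\di\xi ,
\]
and define
\[
e_f(\Gamma,V)=\tau_\Gamma-V\rho_\Gamma+\rho_{f^*(\Gamma)}+\ell_f(V),\qquad \cF_f(\Gamma,V)=\int e_f(\Gamma,V).
\]
With $H=-\Delta-V$, we have $\cF_f=\cE_f-R_f$, where
\[
\cE_f(\Gamma,V)=\Tr\big(H\Gamma+f^*(\Gamma)+f(H)\big),\qquad R_f(V)=\Tr f(H)-\int\ell_f(V).
\]
Since $Et+f^*(t)+f(E)\ge0$, we have $\cE_f\ge0$, with equality for $\Gamma=-f'(H)$.

Inequality \eqref{eq:gradient} states that $\cF_f(\Gamma,V)\ge c_dW(\rho_\Gamma)$ for $f(E)=E_-^\gamma/\gamma$ and all $V\ge0$. The prefactor of $f$ is irrelevant, because $\cF_{\lambda f}(\lambda\Gamma,V)=\lambda\cF_f(\Gamma,V)$. For real functions with $\sum_i\chi_i^2\le1$, Jensen's inequality in an eigenbasis of $\sum_i\chi_i\Gamma_i\chi_i$ gives
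\begin{equation}\label{eq:jensen}
\Tr f^*\Big(\sum_i\chi_i\Gamma_i\chi_i\Big)\le\sum_i\int\chi_i^2\rho_{f^*(\Gamma_i)} .
\end{equation}

We use two known results. The first is the trace inequality of \cite{LT},
\begin{equation}\label{eq:ALT}
\Tr(XYX)^r\le\Tr X^{2r}Y^r\qquad(X,Y\ge0,\ r\ge1).
\end{equation}
The second is the theorem of \cite{LW}: if $\mathcal V$ is a function on $\R^n$ whose values are nonnegative compact operators, then
\begin{equation}\label{eq:LW}
\Tr(-\Delta\otimes1-\mathcal V)_-^{3/2}\le\Lcl(3/2,n)\int_{\R^n}\Tr\mathcal V^{(3+n)/2}.
\end{equation}

The gain comes from one dimension. We apply the argument of Aizenman and Lieb \cite{AL}, but we shift the energy by an amount that depends on the position.

\begin{lemma}\label{lem:1d}
Let $\sigma>3/2$ and $b=\sigma/3-1/2$. For real $U,F\in C_c^\infty(\R)$, let $V=U+bF'-(b^2+\sigma^2)F^2$. Then
\[
\Tr(-\partial_x^2-V)_-^\sigma\le\Lcl(\sigma,1)\int_\R U_+^{\sigma+1/2}.
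\]
\end{lemma}

\begin{proof}
Let $w(x)=\exp\int_0^xF$, $g=w^{-2\sigma}$ and $A=wHw$. The function $w$ is bounded above and below, and $A_-$ has finite rank. Since $H\ge-w^{-1}A_-w^{-1}$, the min-max principle and \eqref{eq:ALT} give
\begin{equation}\label{eq:weighted}
\Tr H_-^\sigma\le\Tr gA_-^\sigma .
\end{equation}
Fix $t>0$ and put
\[
K=(A+t)_-^{1/2},\qquad \Gamma=g^{1/6}Kg^{1/6},\qquad B=g^{1/3}(A+t-\sigma^2w^2F^2)g^{1/3}.
\]
The IMS formula $\sqrt gA\sqrt g=\frac12(gA+Ag)+\sigma^2w^2F^2g$ shows that $\Tr B\Gamma=-\Tr gK^3$. By \eqref{eq:ALT}, $\Tr\Gamma^3\le\Tr gK^3$. Hence
\[
\tfrac23\Tr B_-^{3/2}\ge-\Tr B\Gamma-\tfrac13\Tr\Gamma^3\ge\tfrac23\Tr g(A+t)_-^{3/2}.
\]
Let $m=g^{1/3}w=w^{-2b}$. Then $(\sqrt m)''/\sqrt m=-bF'+b^2F^2$, so
\[
B=m\Big(-\partial_x^2+\frac{(\sqrt m)''}{\sqrt m}-U+tw^{-2}\Big)m .
\]
The Liouville transformation $u\mapsto\sqrt m\,u$, $\mathrm dy=\mathrm dx/m$, is unitary and turns $B$ into $-\partial_y^2-m^2(U-tw^{-2})$. The scalar case of \eqref{eq:LW} now yields
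\[
\Tr g(A+t)_-^{3/2}\le\Lcl(3/2,1)\int_\R m^3(U-tw^{-2})_+^2\di x .
\]
We integrate this using $E_-^\sigma=C_\sigma\int_0^\infty t^{\sigma-5/2}(E+t)_-^{3/2}\di t$, and substitute $t=w^2t'$ on the right. Since $m^3w^{2\sigma-3}=1$, the result is $\Tr gA_-^\sigma\le\Lcl(\sigma,1)\int U_+^{\sigma+1/2}$. We conclude by \eqref{eq:weighted}.
\end{proof}

\begin{proposition}\label{prop:gain}
Let $d\ge2$ and let $f$ be a positive multiple of $E_-^{3/2}$. There is $c_0=c_0(d)>0$ such that
\[
\cF_f(\Gamma,V)\ge c_0W(\rho_\Gamma)
\]
for all periodic states $\Gamma$ and smooth periodic $V\ge0$. In particular, $R_f(V)\le0$.
\end{proposition}

\begin{proof}
Take $\sigma=1+d/2$, so that $b=(d-1)/6>0$. For $U,F\in C_c^\infty(\R^d)$ with $U\ge0$, let $U_F=U+b\,\partial_1F-(b^2+\sigma^2)F^2$. We apply \eqref{eq:LW} in the variables $x_2,\dots,x_d$ to $\mathcal V=(-\partial_1^2-U_F)_-$, and then Lemma~\ref{lem:1d}. This gives
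\begin{equation}\label{eq:dual-gain}
\Tr(-\Delta-U_F)_-^{3/2}\le\Lcl(3/2,d)\int_{\R^d}U^{(3+d)/2}.
\end{equation}
For a finite state $\Gamma$, it follows from $\cE_f(\Gamma,U_F)\ge0$ that
\[
\cF_f(\Gamma,U)\ge-\int\big(bF\partial_1\rho_\Gamma+(b^2+\sigma^2)F^2\rho_\Gamma\big).
\]
The supremum over $F$ is $b^2(b^2+\sigma^2)^{-1}\int\abs{\partial_1\sqrt{\rho_\Gamma}}^2$. Averaging over the coordinate directions, we obtain $\cF_f(\Gamma,U)\ge c_0W(\rho_\Gamma)$ with $c_0=b^2/(d(b^2+\sigma^2))$.

In the periodic case, let $\chi$ be a cut-off with bounded gradient that equals one on a large cube and vanishes at distance one from it. We apply the last inequality to $\chi\Gamma\chi$ and $U=\chi V$, use \eqref{eq:jensen}, divide by the number of cells, and let the cube grow. The choice $\Gamma=-f'(H)$ then gives $R_f(V)\le0$.
\end{proof}

\section{Periodic potentials}\label{sec:periodic}

Fix a smooth non-increasing function $\phi$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $\theta>0$, let
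\[
\phi_\theta(E)=\phi(E/\theta),\qquad f_\theta(E)=\int_E^\infty\phi_\theta .
\]
Every power $E_-^\gamma$ with $\gamma>1$ is a superposition of the functions $f_\theta$. Distinguishing the cases $\abs E\le4\theta$ and $\abs E>4\theta$, one finds
\begin{equation}\label{eq:lip}
(\theta+\abs E)\abs{\phi_\theta(E)-\phi_\theta(E')}\le C\abs{E-E'}.
\end{equation}

Throughout this section, $V$ is smooth and periodic with $0<a\le V\le1$, and $0<\theta\le1$. We write
\[
\delta=\norm{\nabla V}_2,\qquad \Lambda=\log(e/\theta),\qquad Q=\one(H\ge2).
\]
Constants depend only on $d$ and $a$. Our aim is the following estimate.

\begin{proposition}\label{prop:weyl}
For every smooth periodic real function $g$ with $\abs g\le1$,
\begin{equation}\label{eq:weyl}\text{\small$\displaystyle
\Big|\int g\big(\rho_{f_\theta(H)}-\ell_{f_\theta}(V)\big)\Big|\le C\Lambda^5\big(\delta^2+\norm{\nabla g}_2^2\big).$}
\end{equation}
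For every periodic state $\Gamma\le1$,
\begin{equation}\label{eq:stability}
\norm{\nabla(\rho_\Gamma-\rho_{Q\Gamma Q})}_2\le C\Lambda^4\big(\cE_{f_\theta}(\Gamma,V)^{1/2}+\delta\big).
\end{equation}
\end{proposition}

The plan is as follows. A sum rule bounds the error in Weyl's law by a quantity $J$, which measures momentum transitions near energy zero. The same sum rule bounds the local density of states in terms of $J$. This second bound closes the estimate for $J$.

We use the Floquet--Bloch decomposition. For each quasi-momentum $\xi$, let $u_j$ be the orthonormal Bloch eigenfunctions of $H$, with eigenvalues $E_j\ge-1$. \emph{Every sum over eigenfunctions includes the average over $\xi$.} We write $p=-i\nabla$ and $X_{jk}=\langle u_j,Xu_k\rangle$. For $z\ge-1$, we put $\jz=2+z$ and
\[
n_r(z)=\sum_{E_j<z}(z-E_j)^r\abs{u_j}^2,\qquad r=0,1,2.
\]
The bounds $1\le(4\pi t)^{d/2}e^{-tH}(x,x)\le e^t$ and Karamata's theorem give, at every point $x$,
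\begin{equation}\label{eq:apriori}
n_0(z)\le C\jz^{d/2},\qquad \lim_{z\to\infty}z^{-2-d/2}n_2(z)=\Lcl(2,d).
\end{equation}
If $E_j\le z$, then $\abs{\Delta u_j}\le\jz\abs{u_j}$, and interior elliptic estimates give
\begin{equation}\label{eq:elliptic}
\abs{u_j(x)}^2+\jz^{-1}\abs{\nabla u_j(x)}^2\le C\jz^{d/2}\int_{B(x,\jz^{-1/2})}\abs{u_j}^2 .
\end{equation}
In particular, $\sum_{E_j<z}\abs{\nabla u_j}^2\le C\jz^{1+d/2}$.

Next, we sum $\langle Xu_j,(H-E_j)Xu_j\rangle$ over $E_j<z$, for $X=g$ and for $X=p$. The pairs with both energies below $z$ cancel, which leaves
\begin{align}
\sum_{E_j<z\le E_k}(E_k-E_j)\abs{g_{jk}}^2&=\int\abs{\nabla g}^2n_0(z),\label{eq:fsum}\\
S(z):=\sum_{E_j<z\le E_k}(E_k-E_j)\abs{p_{jk}}^2&=\frac12\int\nabla n_0(z)\cdot\nabla V.\label{eq:S}
\end{align}
For a function $h$ vanishing at high energies, $\nabla\rho_{h(H)}$ is the density of $i[p,h(H)]$. Thus, for any vector field $X$,
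\begin{equation}\label{eq:commutator}
\Big|\int X\cdot\nabla\rho_{h(H)}\Big|\le\sum_{j,k}\abs{h(E_j)-h(E_k)}\abs{p_{jk}}\abs{X_{jk}}.
\end{equation}
For $h(E)=(z-E)_+$, the identity $\abs{E_j-E_k}\abs{p_{jk}}=\abs{(\nabla V)_{jk}}$ bounds the right side by $2\norm{n_0(z)}_\infty\delta\norm X_2$. Together with \eqref{eq:S}, this shows that
\begin{equation}\label{eq:n1}
\norm{\nabla n_1(z)}_2\le C\jz^{d/2}\delta,\qquad \int_{-1}^zS\le C\jz^{d/2}\delta^2 .
\end{equation}

\begin{lemma}[Sum rule]\label{lem:sumrule}
Let $f\in C^1(\R)$ vanish at high energies, let $h=-f'$, and let $A=gp-\frac i2\nabla g$. Then
\begin{equation}\label{eq:sumrule}
\int g\Big(V\rho_{h(H)}+\rho_{Hh(H)}-\frac d2\rho_{f(H)}\Big)
=\frac14\int\nabla g\cdot\nabla\rho_{h(H)}+\sum_{j,k}m(E_j,E_k)\re\big(\overline{A_{jk}}\cdot p_{jk}\big),
\end{equation}
where $m(E,E)=0$ and
\[
m(E,E')=\frac{h(E)+h(E')}2-\frac1{E'-E}\int_E^{E'}h .
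\]
\end{lemma}

\begin{proof}
We conjugate each fibre with $e^{i\xi\cdot x}$, so that $\partial_{\xi_i}H=2p_i$ and $\partial_{\xi_i}A_i=g$. The trace of $A_if(H)$ in the fibre is periodic in $\xi$, so its derivative has average zero. By first order perturbation theory,
\[
d\int g\rho_{f(H)}+2\sum_{j,k}\frac{f(E_k)-f(E_j)}{E_k-E_j}\re\big(\overline{A_{jk}}\cdot p_{jk}\big)=0,
\]
where the quotient means $f'(E_j)$ if $E_j=E_k$. The sum converges absolutely, and the identity extends from smooth $f$ to $f\in C^1$. The eigenvalue equation gives
\[
\re\langle Au_j,pu_j\rangle=\int g(V+E_j)\abs{u_j}^2-\frac14\int\nabla g\cdot\nabla\abs{u_j}^2 .
\]
We multiply by $h(E_j)$, sum over $j$, and combine the two identities.
\end{proof}

For $f(E)=(z-E)_+^2$, the bracket on the left of \eqref{eq:sumrule} is
\[
Y_z=2(V+z)n_1(z)-(2+d/2)n_2(z).
\]

\begin{lemma}\label{lem:Y}
If $\abs g\le1$ and $z\ge-1$, then
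\[
\Big|\int gY_z\Big|\le CS(z)+C\jz^{1+d/2}\big(\delta^2+\norm{\nabla g}_2^2\big).
\]
\end{lemma}

\begin{proof}
Write $P=\one(H<z)$, $K_\pm=(H-z)_\pm$ and $\eta^2=\jz^{1+d/2}\norm{\nabla g}_2^2$. The first term on the right of \eqref{eq:sumrule} is controlled by \eqref{eq:n1}. In the second term, only pairs on opposite sides of $z$ contribute. For $E<z\le E'$,
\[
0\le m(E,E')=\frac{(z-E)(E'-z)}{E'-E}\le\min(z-E,E'-z).
\]
By Cauchy--Schwarz, the second term is at most
\[
C\sqrt{S(z)}\Big(\hs{K_+^{1/2}gpP}+\hs{\abs{\nabla g}K_-^{1/2}}\Big).
\]
The last norm is at most $C\eta$. In the first norm, we split $pP=Z+PpP$ with $Z=P^\perp pP$. Since $\norm{pP}^2\le\jz$, the part $PpP$ contributes at most $C\eta$ by \eqref{eq:fsum}. It remains to show that $N(g):=\hs{K_+^{1/2}gZ}$ satisfies
\begin{equation}\label{eq:krein}
N(g)\le2\sqrt{S(z)}+C\eta .
\end{equation}

We use repeated squaring, as in Krein's theorem on symmetrizable operators. The identities $K_+=H-z+K_-$ and $(H-z)Z=K_+Z$, and the IMS formula, give
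\[
N(g)^2=\re\Tr\big(Z^*g^2K_+Z\big)+\hs{\abs{\nabla g}Z}^2+\hs{K_-^{1/2}gZ}^2 .
\]
The second term is at most $C\eta^2$, by $Z=pP-PpP$ and the pointwise bounds on $\rho_P$ and $\tau_P$. So is the third, by \eqref{eq:fsum}. Since $N(1)^2\le S(z)$, we get
\[
N(g)^2\le N(g^2)\sqrt{S(z)}+C\eta^2 .
\]
Let $g_0=g$ and $g_{n+1}=g_n^2/2$. Then $\abs{g_n}\le1$ and $\abs{\nabla g_n}\le\abs{\nabla g}$. Hence $N_*=\sup_nN(g_n)$ is finite and $N_*^2\le2N_*\sqrt{S(z)}+C\eta^2$. This proves \eqref{eq:krein}.
\end{proof}

Let $\psi(E)=\int_E^2(\theta+\abs y)^{-1}\di y$ for $E\le2$, and $\psi(E)=0$ otherwise. By \eqref{eq:S}, the quantity
\[
J=\sum_{j,k}\abs{E_j-E_k}\abs{\psi(E_j)-\psi(E_k)}\abs{p_{jk}}^2
\]
is finite and satisfies
\begin{equation}\label{eq:J}
J=2\int_{-1}^2\frac{S(z)}{\theta+\abs z}\di z=\int\nabla\rho_{\psi(H)}\cdot\nabla V.
\end{equation}

\begin{lemma}[Local density of states]\label{lem:dos}
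For $\theta\le t\le2$, the function $\nu_t=\sum_{\abs{E_j}<t}(\abs{u_j}^2+\abs{\nabla u_j}^2)$ satisfies
\[
\int_{\{\nu_t>C_1t\}}\nu_t^2\le C\Lambda J .
\]
\end{lemma}

\begin{proof}
Let $\theta\le t\le1$. Fix a smooth function $0\le\zeta\le1$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. We apply \eqref{eq:sumrule} with
\[
h=\zeta\tilde h,\qquad \tilde h(E)=\one(E<1)\frac{t^2}{t^2+E^2},\qquad f(E)=\int_E^\infty h\le\pi t,
\]
and put $n=\rho_{\tilde h(H)}$. Since $\tilde h\le Ct^2$ outside $[-a/2,1/2]$, the bracket on the left of \eqref{eq:sumrule} is at least $\frac a2n-Ct$.

For $-1\le E<E'$ and $\omega=E'-E$, we claim that
\begin{equation}\label{eq:kernel}
\big(\abs{m(E,E')}+\abs{h(E)-h(E')}\big)^2\le\frac Ct\,\omega\,\big(\psi(E)-\psi(E')\big)\big(\tilde h(E)+\tilde h(E')\big).
\end{equation}
We may assume $E<1$. With $r=t+\min(\abs E,\abs{E'})$, we have
\[
\tilde h(E)+\tilde h(E')\ge\frac{t^2}{r^2},\qquad \psi(E)-\psi(E')\ge\frac{\omega}{3(r+\omega)} .
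\]
So the right side of \eqref{eq:kernel} dominates $(t/r)^2\min(1,\omega/r)^2$. If $\omega\le r/2$, the left side is at most $C(t^2\omega/r^3)^2$, because $\abs{h'(y)}\le Ct^2(t+\abs y)^{-3}$. If $\omega\ge r/2$, it is at most $C(t^2/r^2+t/\omega)^2$. This proves the claim.

Let $\kappa$ be the multiple of $\exp(-\sqrt{1+\abs x^2})$ with integral one. We take $g=\kappa*\one_B$ for a periodic set $B$. Then $\abs{\nabla g}\le g\le1$, and \eqref{eq:elliptic} gives
\[
\sum_j\tilde h(E_j)\big(\norm{Au_j}^2+\norm{u_j\nabla g}^2\big)\le C\int gn .
\]
By \eqref{eq:sumrule}, \eqref{eq:commutator}, \eqref{eq:kernel} and Cauchy--Schwarz,
\[
\int_B\kappa*n=\int gn\le C_0t\abs B+C\Big(\frac Jt\int gn\Big)^{1/2}.
\]
For $B=\{\kappa*n>2C_0t\}$, this yields $\abs B\le CJ/t^2$. Now $\nu_t\le C\kappa*n$ by \eqref{eq:elliptic}. For large $C_1$ we therefore have $\nu_2\le C_1$ everywhere, and
\[
\abs{\{\nu_t>C_1t\}}\le CJ/t^2\qquad(\theta\le t\le1).
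\]
Since $\nu_t$ increases with $t$, it follows that $\abs{\{\nu_t>C_1t'\}}\le CJ/t'^2$ for $t\le t'\le1$. Integrating against $t'\di t'$ proves the lemma.
\end{proof}

The next step uses a decomposition in energy, in the spirit of \cite{Ru,FLLS}.

\begin{lemma}\label{lem:density}
Let $D$ be bounded, self-adjoint and periodic, and put $\cN^2=\Tr D(\theta+\abs H)D$. Then
\[
\norm{\rho_{D-QDQ}}_{H^1}\le C\Lambda\big(\cN+\norm D\sqrt{\Lambda J}\big).
\]
\end{lemma}

\begin{proof}
Let $\Pi_t=\one(\abs H<t)$, so that $\Pi_2=1-Q$. Let $t_*$ be the power of two in $[\theta,2\theta)$. With $t$ running over the powers of two in $(t_*,2]$,
\[
D-QDQ=QD\Pi_2+\Pi_2DQ+\Pi_{t_*}D\Pi_{t_*}+\sum_t\big((\Pi_t-\Pi_{t/2})D\Pi_t+\Pi_{t/2}D(\Pi_t-\Pi_{t/2})\big).
\]
There are at most $C\Lambda$ terms. Up to taking adjoints, each has the form $T=\Pi'D\Pi$, with spectral projections $\Pi'$ and $\Pi\le\Pi_t$. Its density is the sum of $(\Pi'Du_j)\overline{u_j}$ over the eigenfunctions in the range of $\Pi$. Hence
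\[
\abs{\rho_T}+\abs{\nabla\rho_T}\le2\sqrt{\alpha\nu_t},\qquad \alpha=\rho_{\Pi'D^2\Pi'}+\tau_{\Pi'D^2\Pi'} .
\]
Moreover, $\int\alpha\le\Tr D\Pi'(2+H)D$.

If $\Pi'=Q$, then $\int\alpha\le2\cN^2$, and $\nu_2$ is bounded. In all other terms, $\Pi'\le\Pi_t$ and $\theta+\abs H\ge t/2$ on the range of $\Pi'$. Then $\int\alpha\le8\cN^2/t$ and $\alpha\le\norm D^2\nu_t$, so
\[
\sqrt{\alpha\nu_t}\le\sqrt{C_1t\alpha}+\norm D\,\nu_t\one(\nu_t>C_1t).
\]
We conclude by Lemma~\ref{lem:dos}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weyl}]
{\bf Bound on $J$.}
On $[-1,\infty)$ we have $0\le\psi\le C\Lambda$. Distinguishing whether or not $\abs{E-E'}\le(\theta+\abs E)/2$, we find
\[
(\theta+\abs E)\abs{\psi(E)-\psi(E')}\le C\Lambda\abs{E-E'}.
\]
Thus $D=i[p_i,\psi(H)]$ satisfies $QDQ=0$, $\norm D\le C\Lambda$ and $\cN^2\le C\Lambda J$. Lemma~\ref{lem:density} gives $\norm{\nabla\rho_{\psi(H)}}_2\le C\Lambda^{5/2}\sqrt J$. Inserting this in \eqref{eq:J}, we obtain
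\begin{equation}\label{eq:Jbound}
J\le C\Lambda^5\delta^2 .
\end{equation}

\noindent{\bf The local Weyl law.}
The function $\beta=f_\theta''$ is supported in $[-2\theta,-\theta]$, has integral one, and satisfies $0\le\beta(z)\le C/(\theta+\abs z)$. We have $f_\theta(E)=-\frac12\int\beta'(z)(z-E)_+^2\di z$. For $a\le v\le1$, define
\begin{equation}\label{eq:G1}
G(v,z)=\int_0^1t^{2+d/2}\beta'\big(t(v+z)-v\big)\di t .
\end{equation}
This function solves $\partial_z((v+z)G)+(2+d/2)G=\beta'$. If $v+z>0$, then
\begin{equation}\label{eq:G2}
G(v,z)=\frac{\beta(z)}{v+z}-\frac{2+d/2}{(v+z)^{3+d/2}}\int_{-v}^z(v+y)^{1+d/2}\beta(y)\di y .
\end{equation}
Since $\partial_zn_2=2n_1$ and $n_2(-1)=0$, an integration by parts gives
\[
\int_{-1}^Z\beta'(z)n_2(z)\di z=(V+Z)G(V,Z)n_2(Z)-\int_{-1}^ZG(V,z)Y_z\di z .
\]
For $Z\ge0$, the left side is $-2\rho_{f_\theta(H)}$. By \eqref{eq:apriori} and \eqref{eq:G2}, the boundary term converges boundedly to $-2\ell_{f_\theta}(V)$ as $Z\to\infty$. Therefore
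\[
\int g\big(\rho_{f_\theta(H)}-\ell_{f_\theta}(V)\big)=\frac12\int_{-1}^\infty\Big(\int g\,G(V,z)Y_z\Big)\di z .
\]

We have $\abs G+\abs{\partial_vG}\le C(\beta(z)+\jz^{-3-d/2})$. Indeed, if $\theta\le a/4$, then $G$ vanishes for $z\le-a/2$, and we use \eqref{eq:G2} for larger $z$. If $\theta\ge a/4$, we use \eqref{eq:G1} for $z\le0$ and \eqref{eq:G2} for $z\ge0$. By Lemma~\ref{lem:Y}, applied to a multiple of $gG(V,z)$, the left side of \eqref{eq:weyl} is at most
\[
C\int_{-1}^\infty\big(\beta(z)+\jz^{-3-d/2}\big)\Big(S(z)+\jz^{1+d/2}\big(\delta^2+\norm{\nabla g}_2^2\big)\Big)\di z .
\]
By \eqref{eq:n1} and \eqref{eq:J}, this is at most $C(J+\delta^2+\norm{\nabla g}_2^2)$. Now \eqref{eq:weyl} follows from \eqref{eq:Jbound}.

\noindent{\bf The density of a general state.}
Every $t\in[0,1]$ equals $\phi_\theta(y)$ for some $y$, and then
\[
Et+f_\theta^*(t)+f_\theta(E)=\int_y^E\big(t-\phi_\theta(y')\big)\di y'\ge c\,(\theta+\abs E)\big(t-\phi_\theta(E)\big)^2 .
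\]
To see the inequality, note that the integrand has a fixed sign. By \eqref{eq:lip}, its modulus is at least $\frac12\abs{t-\phi_\theta(E)}$ within distance $c(\theta+\abs E)\abs{t-\phi_\theta(E)}$ of $E$.

We set $E=E_j$, replace $t$ by $\Gamma$, take the expectation in $u_j$, and sum over $j$. This shows that $D=\Gamma-\phi_\theta(H)$ satisfies $\cN^2\le C\cE_{f_\theta}(\Gamma,V)$. By Lemma~\ref{lem:density},
\[
\norm{\nabla(\rho_\Gamma-\rho_{Q\Gamma Q}-\rho_{\phi_\theta(H)})}_2\le C\Lambda\big(\cE_{f_\theta}(\Gamma,V)^{1/2}+\sqrt{\Lambda J}\big).
\]
Finally, $D=i[p_i,\phi_\theta(H)]$ satisfies $QDQ=0$, $\norm D\le C$ and $\cN^2\le CJ$, by \eqref{eq:lip} and $\abs{\phi_\theta'}\le C\abs{\psi'}$. The same lemma gives $\norm{\nabla\rho_{\phi_\theta(H)}}_2\le C\Lambda\sqrt{\Lambda J}$. With \eqref{eq:Jbound}, this proves \eqref{eq:stability}.
\end{proof}

\section{Lowering the exponent}\label{sec:lowering}

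From now on, $d\ge2$, $\gamma=3/2-\eps$ and $s=\gamma-1$, with $0\le\eps\le1/4$. We work with
\[
f^{(s)}=\int_0^\infty f_\theta\,\theta^{s-1}\di\theta,
\]
which is a positive multiple of $E_-^\gamma$. In the next proposition, it is essential that $c_1$ does not depend on $a$.

\begin{proposition}\label{prop:window}
There is $c_1=c_1(d)>0$ with the following property. For all $a,\eta\in(0,1)$ there is $\eps_0>0$ such that, if $\eps\le\eps_0$, then
\[
\cF_{f^{(s)}}(\Gamma,V)\ge c_1\int_{\{\rho_\Gamma\ge\eta\}}\abs{\nabla\sqrt{\rho_\Gamma}}^2-\eta\int\abs{\nabla V}^2
\]
for all periodic states $\Gamma$ and smooth periodic $V$ with $a\le V\le1$.
\end{proposition}

\begin{proof}
Write $\Gamma=-(f^{(s)})'(A)$, where $A\le0$ is a function of $\Gamma$. Put
\[
\Gamma_\theta=\phi_\theta(A),\qquad \cE_\theta=\cE_{f_\theta}(\Gamma_\theta,V)\ge0,\qquad R_\theta=R_{f_\theta}(V).
\]
Note that $R_\theta=0$ for $\theta\ge1$. The expression $f^*(-f'(E))=Ef'(E)-f(E)$ is linear in $f$, so
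\[
\cF_{f^{(s)}}(\Gamma,V)=\int_0^\infty(\cE_\theta-R_\theta)\,\theta^{s-1}\di\theta .
\]
On $(0,1]$, the weight $\mu(\theta)=\theta^{s-1}-\theta^{-1/2}$ satisfies $0\le\mu\le\eps\Lambda\theta^{s-1}$. We split $\Gamma=\Gamma^{(1)}+\Gamma^{(2)}+\Gamma^{(3)}$, where
\[
\Gamma^{(1)}=\int_0^1\Gamma_\theta\,\theta^{-1/2}\di\theta,\qquad
\Gamma^{(2)}=\int_0^1\Gamma_\theta\,\mu\di\theta,\qquad
\Gamma^{(3)}=\int_1^\infty\Gamma_\theta\,\theta^{s-1}\di\theta .
\]

\noindent{\bf The energy.}
Define
\[
X=\int_0^\infty\cE_\theta\,\theta^{s-1}\di\theta-\int_0^1R_\theta\,\theta^{-1/2}\di\theta .
\]
By \eqref{eq:weyl} with $g=1$,
\begin{equation}\label{eq:X1}
X=\cF_{f^{(s)}}(\Gamma,V)+\int_0^1R_\theta\,\mu\di\theta\le\cF_{f^{(s)}}(\Gamma,V)+C\eps\delta^2 .
\end{equation}
Since $f^{(1/2)}\ge\int_0^1f_\theta\,\theta^{-1/2}\di\theta$, the definition of $f^*$ gives
\[
(f^{(1/2)})^*(\Gamma^{(1)})\le\int_0^1f_\theta^*(\Gamma_\theta)\,\theta^{-1/2}\di\theta ,
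\]
where all operators are functions of $A$. Hence $X\ge\cF_{f^{(1/2)}}(\Gamma^{(1)},V)$. Both assertions of Proposition~\ref{prop:gain} now apply, and give
\begin{equation}\label{eq:X2}
X\ge c_0W(\rho_{\Gamma^{(1)}}),\qquad X\ge\int_0^\infty\cE_\theta\,\theta^{s-1}\di\theta .
\end{equation}

\noindent{\bf The density.}
We write $\rho_\Gamma=\varrho+r$, where $\varrho$ is the density of $\Gamma^{(1)}+Q\Gamma^{(2)}Q+\Gamma^{(3)}$. Recall that $-\Delta\le H+1$, and note that $f_\theta^*(t)\ge\theta t$. For $\theta\ge1$, this gives $\int\tau_{\Gamma_\theta}\le\cE_\theta$. For $\theta\le1$, we evaluate $\cE_\theta$ in the basis $u_j$ and keep only the terms with $E_j\ge2$. This gives
\[
\int\tau_{Q\Gamma_\theta Q}\le\tfrac32\Tr HQ\Gamma_\theta Q\le\tfrac32\cE_\theta .
\]
By \eqref{eq:X2} and the subadditivity of $W$,
\[
W(\varrho)\le(c_0^{-1}+2)X .
\]
The remainder is $r=\int_0^1(\rho_{\Gamma_\theta}-\rho_{Q\Gamma_\theta Q})\mu\di\theta$. By \eqref{eq:stability}, Cauchy--Schwarz and \eqref{eq:X2},
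\[
\norm{\nabla r}_2\le C\eps\int_0^1\Lambda^5\big(\sqrt{\cE_\theta}+\delta\big)\theta^{s-1}\di\theta\le C\eps\big(\sqrt X+\delta\big).
\]
Finally, $Q\Gamma^{(2)}Q\le2\Gamma^{(2)}+2Q^\perp\Gamma^{(2)}Q^\perp$ and $\norm{\Gamma^{(2)}}\le C\eps$. Thus $\varrho\le2\rho_\Gamma+C\eps$.

For small $\eps$, we therefore have $\varrho\le3\rho_\Gamma$ on $\{\rho_\Gamma\ge\eta\}$, and
\[
\int_{\{\rho_\Gamma\ge\eta\}}\abs{\nabla\sqrt{\rho_\Gamma}}^2\le6W(\varrho)+\frac{\norm{\nabla r}_2^2}{2\eta}\le(6c_0^{-1}+13)X+\frac{C\eps^2}\eta\delta^2 .
\]
By \eqref{eq:X1}, the proposition holds with $c_1=(6c_0^{-1}+13)^{-1}$.
\end{proof}

\section{Localization}\label{sec:localization}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:gradient}. We apply Proposition~\ref{prop:window} to windows of $M$ consecutive dyadic values of the potential. Each window gains a gradient term on about $M$ scales, and pays for localization only at its two ends. We choose $M$ first and $\eps$ afterwards.

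\begin{proof}[Proof of Theorem~\ref{thm:gradient}]
By approximation and lower semicontinuity of the right side of \eqref{eq:gradient}, we may assume that $\Gamma$ is a finite sum of operators $|u_n\rangle\langle u_n|$ with $u_n\in C_c^\infty$. We repeat it periodically, with a cell that contains all the supports in its interior. Let $f=f^{(s)}$ and $\rho=\rho_\Gamma$. The potential minimizing $\cF_f(\Gamma,V)$ is given by $\ell_f'(V)=\rho$, so that $\rho$ is a constant multiple of $V^{s+d/2}$. We must show that $\cF_f(\Gamma,V)\ge c_dW(\rho)$ for this $V$.

Below, $C$ depends only on $d$. For $k\in\Z$, put
\[
W_k=\int_{\{2^k\le V<2^{k+1}\}}\abs{\nabla\sqrt\rho}^2,\qquad \widetilde W_k=W_{k-1}+W_k+W_{k+1}.
\]
Under the scaling
\[
V(x)\mapsto\lambda^2V(\lambda x),\qquad \Gamma(x,y)\mapsto\lambda^{2s+d}\Gamma(\lambda x,\lambda y),
\]
the densities $e_f$ and $\abs{\nabla\sqrt\rho}^2$ acquire the same factor. We may therefore normalize the size of $V$ separately in each estimate.

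\noindent{\bf Cut-offs.}
Fix a smooth non-decreasing function $\vartheta$, equal to $0$ on $[0,1]$ and to $\pi/2$ on $[2,\infty)$. Let $\chi_k=\cos\vartheta(2^{-k}V)$ and $\bar\chi_k=\sin\vartheta(2^{-k}V)$. For $l>k$, the function $\chi_{k,l}=\bar\chi_k\chi_l$ satisfies
\[
\chi_{k,l}^2=\chi_l^2-\chi_k^2,\qquad \chi_k^2+\chi_{k,l}^2+\bar\chi_l^2=1 .
\]
Fix also smooth functions $\zeta_\pm$ with $0\le\zeta_\pm'\le1$. We require that $\zeta_-$ be constant on $[0,1/2]$ and the identity on $[1,\infty)$, and that $\zeta_+$ be the identity on $[0,2]$ and constant on $[4,\infty)$. For $l\ge k$, put
\[
V_{k,l}=2^l\zeta_+\big(2^{k-l}\zeta_-(2^{-k}V)\big),\qquad V_k=V_{k,k}.
\]
All these functions are smooth, and $2^{k-1}\le V_{k,l}\le2^{l+2}$. On the supports of $\chi_k$, $\chi_{k,l}$ and $\bar\chi_l$, the potential $V_{k,l}$ equals $V_k$, $V$ and $V_l$, respectively.

\noindent{\bf The ends of a window.}
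Let $H_k=-\Delta-V_k$ and $\Gamma_k=-f'(H_k)$, and let $\rho_k$ be the density of $\Gamma_k$. The eigenvalue equation gives
\[
e_f(\Gamma_k,V_k)=\tfrac12\Delta\rho_k-\rho_{f(H_k)}+\ell_f(V_k).
\]
We scale $2^{k+2}$ to $1$. Then $1/8\le V_k\le1$, $\rho_k\le C$, and
\[
\norm{\nabla V_k}_2^2+\norm{\nabla\chi_k}_2^2+\norm{\nabla\bar\chi_k}_2^2\le C\widetilde W_k .
\]
We use Proposition~\ref{prop:weyl} with $a=1/8$, taking $\phi_\theta(H_k)$ as the state in \eqref{eq:stability}, and integrate against $\theta^{s-1}\di\theta$ over $(0,1]$. This gives $\norm{\nabla\rho_k}_2^2\le C\widetilde W_k$ in the present normalization, and
\begin{equation}\label{eq:ends}
\int g\,e_f(\Gamma_k,V_k)\le C\widetilde W_k\qquad\text{for }g=\chi_k^2\text{ and }g=\bar\chi_k^2 .
\end{equation}

\noindent{\bf One window.}
Let $l=k+M$ with $M\ge2$, and consider the periodic state
\[
\widetilde\Gamma=\chi_k\Gamma_k\chi_k+\chi_{k,l}\Gamma\chi_{k,l}+\bar\chi_l\Gamma_l\bar\chi_l .
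\]
For each of its three parts we use the identity
\[
\tau_{\chi\Gamma\chi}=\chi^2\tau_\Gamma+\chi\nabla\chi\cdot\nabla\rho_\Gamma+\abs{\nabla\chi}^2\rho_\Gamma .
\]
The last two terms live where $2^k\le V\le2^{k+1}$ or $2^l\le V\le2^{l+1}$. By the previous step, their integrals are at most $C(\widetilde W_k+\widetilde W_l)$. With \eqref{eq:jensen} and \eqref{eq:ends}, we obtain
\begin{equation}\label{eq:upper}
\cF_f(\widetilde\Gamma,V_{k,l})\le\int\chi_{k,l}^2\,e_f(\Gamma,V)+C(\widetilde W_k+\widetilde W_l),
\end{equation}
where $C$ does not depend on $M$.

Now we scale $2^{l+2}$ to $1$ and apply Proposition~\ref{prop:window} with $a=2^{-M-3}$. On $\{2^{k+1}<V<2^l\}$, the density of $\widetilde\Gamma$ is $\rho$. We choose $\eta=\eta(d,M)$ so small that $\rho\ge\eta$ on this set, and that $\eta\abs{\nabla V}^2\le M^{-1}\abs{\nabla\sqrt\rho}^2$ wherever $a\le V\le1$. For $\eps\le\eps_0(d,M)$, this gives
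\begin{equation}\label{eq:lower}
\cF_f(\widetilde\Gamma,V_{k,l})\ge c_1\sum_{i=k+1}^{l-1}W_i-\frac1M\sum_{i=k-1}^{l+1}W_i .
\end{equation}

\noindent{\bf Averaging.}
We have $\sum_k\chi_{k,k+M}^2=M$ on $\{V>0\}$, while $e_f(\Gamma,V)$ vanishes almost everywhere on $\{V=0\}$. Summing \eqref{eq:upper} and \eqref{eq:lower} over $k\in\Z$, we find
\[
M\cF_f(\Gamma,V)\ge\Big(c_1(M-1)-\frac{M+3}M-6C\Big)W(\rho).
\]
Fix $M=M(d)$ so large that the bracket is at least $c_1M/2$. The theorem follows with $c_d=c_1/2$ and $\gamma_d=3/2-\eps_0(d,M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let first $\gamma=\gamma_d$. Given $0\le V\in L^{\gamma+d/2}(\R^d)$, let $E_j$ be the negative eigenvalues of $-\Delta-V$, with orthonormal eigenfunctions $u_j$. We apply \eqref{eq:gradient} to $\sum_{j\le N}\abs{E_j}^{\gamma-1}|u_j\rangle\langle u_j|$, whose density we call $\rho_N$. This gives
\[
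\frac1\gamma\sum_{j\le N}\abs{E_j}^\gamma+c_dW(\rho_N)\le\int\big(V\rho_N-e^{\rm TF}_\gamma(\rho_N)\big)\le\frac1\gamma\Lcl(\gamma,d)\int V^{\gamma+d/2}.
\]
Hence $L(\gamma,d)=\Lcl(\gamma,d)$.

Since the middle term is nonnegative, $\rho_N$ increases to a function $\rho$ in the dual space of $L^{\gamma+d/2}$. If $V$ were an optimizer, then $W(\rho_N)\to0$. So $\rho$ would be constant, hence zero, which is impossible.

For $\gamma>\gamma_d$, we argue as in \cite{AL}. We apply the inequality at $\gamma_d$ to $(V-t)_+$ and integrate against $t^{\gamma-\gamma_d-1}\di t$. This preserves the semiclassical constant. The resulting inequality is strict if $V\ne0$, because it is strict for all small $t$.
\end{proof}

\section{The sum of the eigenvalues}\label{sec:sum}

The best known bound for $\gamma=1$ is $L(1,d)\le\frac2{\sqrt3}\Lcl(1,d)$, which follows from \cite{RS} and \cite{LW}. Lemma~\ref{lem:1d} shows that it is not optimal for $d\ge3$, although the improvement is numerically small.

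\begin{proposition}
For $d\ge3$, we have $L(1,d)<\frac2{\sqrt3}\Lcl(1,d)$.
\end{proposition}

\begin{proof}
Read and Schulz \cite{RS} proved, for operator-valued potentials on the line,
\[
\Tr(-\partial_x^2\otimes1-\mathcal V)_-\le\tfrac2{\sqrt3}\Lcl(1,1)\int_\R\Tr\mathcal V^{3/2}.
\]
We use this in one variable and \eqref{eq:dual-gain} in the other $d-1\ge2$ variables. Write $I=\int e_1^{\rm TF}(\rho_\Gamma)$. As in the proof of Proposition~\ref{prop:gain}, every finite state $\Gamma\le1$ then satisfies
\[
\Tr(-\Delta\Gamma)\ge(3/4)^{1/d}I+cW(\rho_\Gamma),
\]
with $c=c(d)>0$. Seiringer and Solovej \cite{SS} showed that, for every $t>0$,
\[
\Tr(-\Delta\Gamma)\ge e^{-t(1+d/2)}I-\frac2{d^2t}W(\rho_\Gamma).
\]
Choose $t$ with $e^{-t(1+d/2)}>(3/4)^{1/d}$, and take the convex combination in which $W$ cancels. This gives $\Tr(-\Delta\Gamma)\ge\lambda I$ with $\lambda>(3/4)^{1/d}$. By duality, $L(1,d)\le\lambda^{-d/2}\Lcl(1,d)$.
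\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M.~Aizenman and E.~H.~Lieb, {\it On semi-classical bounds for eigenvalues of Schr\"odinger operators}, Phys. Lett. A {\bf 66} (1978) 427--429.

\bibitem{BL} R.~D.~Benguria and M.~Loss, {\it A simple proof of a theorem of Laptev and Weidl}, Math. Res. Lett. {\bf 7} (2000) 195--203.

\bibitem{BVV1} R.~D.~Benguria, C.~Vallejos and H.~Van Den Bosch, {\it Gagliardo--Nirenberg--Sobolev inequalities for convex domains in $\R^d$}, arXiv:1802.01740.

\bibitem{BVV2} R.~D.~Benguria, C.~Vallejos and H.~Van Den Bosch, {\it Existence and non-existence of minimizers for Poincar\'e--Sobolev inequalities}, arXiv:1810.05698.

\bibitem{Fr} R.~L.~Frank, {\it The Lieb--Thirring inequalities: recent results and open problems}, Proc. Sympos. Pure Math. {\bf 104} (2021) 45--86.

\bibitem{FGL} R.~L.~Frank, D.~Gontier and M.~Lewin, {\it The nonlinear Schr\"odinger equation for orthonormal functions II: Application to Lieb--Thirring inequalities}, Commun. Math. Phys. {\bf 384} (2021) 1783--1828.

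\bibitem{FLLS} R.~L.~Frank, M.~Lewin, E.~H.~Lieb and R.~Seiringer, {\it A positive density analogue of the Lieb--Thirring inequality}, Duke Math. J. {\bf 162} (2013) 435--495.

\bibitem{HS} E.~M.~Harrell and J.~Stubbe, {\it On trace identities and universal eigenvalue estimates for some partial differential operators}, Trans. Amer. Math. Soc. {\bf 349} (1997) 1797--1809.

\bibitem{HR} B.~Helffer and D.~Robert, {\it Riesz means of bounded states and semi-classical limit connected with a Lieb--Thirring conjecture II}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 53} (1990) 139--147.

\bibitem{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, {\it ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules}, Phys. Rev. A {\bf 16} (1977) 1782--1785.

\bibitem{LW} A.~Laptev and T.~Weidl, {\it Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. {\bf 184} (2000) 87--111.

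\bibitem{LLS} M.~Lewin, E.~H.~Lieb and R.~Seiringer, {\it The local density approximation in density functional theory}, Pure Appl. Anal. {\bf 2} (2020) 35--73.

\bibitem{LT} E.~H.~Lieb and W.~Thirring, {\it Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities}, in Studies in Mathematical Physics, Princeton University Press, 1976, 269--303.

\bibitem{Nam} P.~T.~Nam, {\it Lieb--Thirring inequality with semiclassical constant and gradient error term}, J. Funct. Anal. {\bf 274} (2018) 1739--1746.

\bibitem{OA} OpenAI, {\it Sharp one-dimensional Lieb--Thirring constants}, and {\it Sharp one-dimensional Lieb--Thirring inequalities for matrix potentials}, preprints (2026), github.com/openai/math.

\bibitem{RS} L.~Read and M.~R.~Schulz, {\it The sharp one-dimensional Lieb--Thirring inequality for the sum of eigenvalues}, arXiv:2609.10478.

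\bibitem{Ru} M.~Rumin, {\it Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J. {\bf 160} (2011) 567--597.

\bibitem{SS} R.~Seiringer and J.~P.~Solovej, {\it A simple approach to Lieb--Thirring type inequalities}, J. Funct. Anal. {\bf 285} (2023) 110129.

\bibitem{St} J.~Stubbe, {\it Universal monotonicity of eigenvalue moments and sharp Lieb--Thirring inequalities}, J. Eur. Math. Soc. {\bf 12} (2010) 1347--1353.

\end{thebibliography}

\end{document}
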